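# The classical limit of quantum molecular dynamics at positive density, to all orders and uniformly in the number of atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ quantum particles with a stable pair interaction and no mean-field scaling, starting from Gaussian wave packets. We prove that the semiclassical expansion of expectation values holds to every order, with an error per particle that is independent of $N$. For the three-dimensional Lennard-Jones fluid with thermally distributed centres, this holds at every density and temperature and on every bounded time interval. Along classical trajectories with bounded velocities and separated particles, it holds up to times of order $\log(1/\varepsilon)$, and Ohsawa's symplectic Gaussian dynamics is accurate to second order uniformly in $N$. The particles may be bosons, fermions or distinguishable.

## 1. Introduction

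Let $X$ be $\mathbb R^n$ or a torus $(\mathbb R/L\mathbb Z)^n$, and consider
$$
i\varepsilon\,\partial_t\psi_t=H\psi_t,\qquad H=\tfrac12\sum_{m=1}^N\hat p_m^2+V,\qquad V=\sum_{m<m'}v(x_m-x_{m'}),\qquad \hat p_m=-i\varepsilon\nabla_{x_m}.
$$
Classical molecular dynamics and Gaussian wave packet dynamics are used because $N$ is large, while $\varepsilon$ is small but fixed. To justify them, one needs error bounds that do not deteriorate with $N$.

Such bounds cannot come from approximating the wave function in norm. For $N/2$ identical non-interacting molecules, the overlap of the exact and approximate wave functions is the $(N/2)$-th power of the overlap for one molecule. The question must therefore be posed for expectation values.

### Previous results

*Fixed dimension.* Following Hepp [1] and Hagedorn [2], expansions to all orders are known up to the Ehrenfest time [3, 4]. Ohsawa [5] proved that his symplectic Gaussian dynamics gives mean position and momentum with error $O(\varepsilon^{3/2})$. Burkhard, Dörich, Hochbruck and Lasser [6] proved the error $O(\varepsilon^2)$ for variational Gaussians. Barbiero and Vaníček [7] observed the same order numerically for Ohsawa's dynamics. Singular potentials were treated at leading order in [8]. These results are not uniform in the dimension.

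*Large systems.* Golse and Paul [9] proved the leading-order classical limit uniformly in $N$ for the mean-field interaction $v/N$, with $\nabla v$ bounded and Lipschitz. For the same scaling, see [10] for termwise convergence of the expansion and [11] for Coulomb forces with monokinetic data. Extended Fermi gases were treated in a high-density mean-field regime in [12]. For unscaled interactions, [13] treats the classical limit of equilibrium states.

To my knowledge, no bound uniform in $N$ was known for the dynamics of a continuum fluid with an unscaled interaction, even at leading order.

### The Lennard-Jones fluid

Let $\operatorname{Op}$ be the semiclassical Weyl quantization. Define
$$
W^\varepsilon_t(a)=\Big\langle\psi_t,\sum_{m}\operatorname{Op}(a)_m\psi_t\Big\rangle,\qquad
\|W\|_{-K}=\sup\{|W(a)|:a\in C_b^\infty(X\times\mathbb R^n),\ \|a\|_{C^K}\le1\}.
$$
Take $X=(\mathbb R/L\mathbb Z)^3$ with $L\ge2$ and $N=\varrho L^3$. Let $v$ be the periodization of $|x|^{-12}-|x|^{-6}$. Draw $(q_j,p_j)_{j\le N}$ from the classical canonical Gibbs measure at inverse temperature $\beta$.

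An uncut Gaussian has infinite energy for this potential. We therefore fix a smooth $0\le\zeta_0\le1$, supported in $|x|<1$ and equal to $1$ on $|x|\le\frac12$, and use the normalized packets
$$
\varphi_j(x)\propto\zeta_0\Big(\frac{x-q_j}{r_j}\Big)\exp\Big(\frac{i p_j\cdot(x-q_j)}\varepsilon-\frac{|x-q_j|^2}{2\varepsilon}\Big),\qquad r_j=\min\Big(\varepsilon^{1/3},\ \tfrac14\min_{l\ne j}|q_j-q_l|\Big).
$$
Let $\psi_0$ be $\bigotimes_j\varphi_j$, or its normalized symmetrization or antisymmetrization.

**Theorem 1.** *For all $\varrho,\beta,T>0$ and $M\ge1$ there are $C,K,\varepsilon_0$, independent of $N$, such that for $0<\varepsilon\le\varepsilon_0$*
$$
\frac1N\,\mathbb E\sup_{0\le t\le T}\Big\|W_t^\varepsilon-\sum_{j<M}\varepsilon^jW_t^{(j)}\Big\|_{-K}\le C\varepsilon^M,\qquad
\frac1N\,\mathbb E\sup_{0\le t\le T}\|W_t^{(j)}\|_{-K}\le C\quad(j<M).
$$
*Here $W_t^{(0)}=\sum_i\delta_{(q_i(t),p_i(t))}$ is given by Newton's equations. The $W_t^{(j)}$ do not depend on $\varepsilon$. They are given by the linear ordinary differential equations (2) below, with all atoms included.*

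The supremum over observables is inside the expectation, so the observables may resolve individual atoms. The case $M=1$ justifies classical molecular dynamics in the thermodynamic limit. The correction $W^{(1)}$ is the linearization of Ohsawa's dynamics.

Theorem 1 follows from a deterministic result, Theorem 2, for general stable potentials. The errors are averaged over the atoms, and Coulomb tails are not covered. The state in Theorem 1 is not the quantum Gibbs state.

### Method

When $N\to\infty$ at fixed $\varepsilon$, we cannot exclude that some particles stray from their classical paths, cluster, or enter the singular core. We never follow these particles. We use observables attached to moving cells, which switch off when a second particle approaches. Such observables never see the singularity. Stray particles affect them only through their number and their kinetic energy. Energy conservation and thermodynamic stability then bound that kinetic energy, which closes a Gronwall inequality.

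The argument borrows from the modulated energy method (as in [11]) and from Pickl's counting of bad particles [14]. The hierarchy (2) is a form of the moment equations of [15, 16].

## 2. The deterministic theorem

### Hypotheses

Fix $s>n$ and $r_0,r,\Lambda>0$. Put $\kappa(x)=(1+|x|)^{-s}$, where $|x|$ is the distance to $0$ in $X$. On the torus assume $L\ge2(r_0+5r)$.

**Potential.** The function $v:X\to(-\infty,\infty]$ is even and Borel, and satisfies:

* *Stability:* $\sum_{m<m'\le N'}v(x_m-x_{m'})\ge-B_0N'$ for every $N'$ and every configuration.
* *Decay:* $v$ is smooth on $|x|>r_0$, with $|\partial^\alpha v|\le c_\alpha\kappa$ there.

Nothing else is assumed in the core. The operator $H$ is defined by its closed form $\mathfrak h$ on
$$\mathcal Q=\Big\{\psi\in H^1(X^N):\int|V||\psi|^2<\infty\Big\},$$
and acts in the $L^2$ closure of $\mathcal Q$. We call $n,s,r_0,r,\Lambda,B_0,(c_\alpha)$ *the data*.

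**Classical motion.** Let $q_1,\dots,q_N$ be continuous paths on $[0,T]$. Let $\mathcal R\subset\{1,\dots,N\}$ be a set of *regular* atoms, meaning that for $i\in\mathcal R$ and $t\in[0,T]$
$$
\dot q_i=p_i,\quad \dot p_i=-\sum_{j\ne i}\nabla v(q_i-q_j),\qquad |p_i|,|\dot p_i|\le\Lambda,\qquad \min_{j\neq i}|q_i-q_j|\ge r_0+5r. \tag{1}
$$
The other $N_{\rm ex}$ atoms are *exceptional*. Write $Z_i=(q_i,p_i)$ and $q_{il}=q_i-q_l$. The *cell* of $i\in\mathcal R$ is the ball $D_i(t)$ of radius $r$ around $q_i(t)$.

**Initial state.** As above, $\psi_0$ is a product, possibly symmetrized or antisymmetrized, of normalized functions $\varphi_j\in H^1(X)$ with disjoint supports. We assume $\psi_0\in\mathcal Q$. Fix $M\ge1$ and $\eta\in[\varepsilon,1]$.

For $i\in\mathcal R$, let $\phi_i$ be a normalized Gaussian centred at $Z_i(0)$ with Hagedorn width matrices $Q_i,P_i$, as in [5]. Its Wigner function is the normal density with covariance
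$$\varepsilon S_i,\qquad S_i=\tfrac12\operatorname{Re}\binom{Q_i}{P_i}\binom{Q_i}{P_i}^{*}.$$
We assume
$$
\varepsilon\|Q_i\|^2,\ \varepsilon\|P_i\|^2\le\eta,\qquad \operatorname{supp}\varphi_i\subset D_i(0),\qquad \|\varphi_i-\phi_i\|+\|\hat p(\varphi_i-\phi_i)\|\le\eta^M .
$$
For cut-off standard coherent states and small $\varepsilon$, one can take $\eta=\varepsilon$.

Each exceptional $\varphi_j$ is supported at distance at least $r_0+3r$ from all $q_i(0)$, $i\in\mathcal R$. Let $E_{\rm ex}$ be the energy of $\bigotimes_{j\notin\mathcal R}\varphi_j$, and put $\mathcal X=N_{\rm ex}+\max(E_{\rm ex},0)$.

### The coefficients

From now on the indices $i,l$ range over $\mathcal R$. Let $z_i=(\xi_i,\pi_i)\in\mathbb R^{2n}$ be the displacement from $Z_i(t)$. For $|y|\le2r$ put
$$
u_{il}(y)=v(q_{il}+y)-v(q_{il})-\nabla v(q_{il})\cdot y .
$$
Extend $u_{il}$ to $\mathbb R^n$ by multiplying this expression by a fixed radial cutoff that equals $1$ on $|y|\le 2r$ and is supported in $|y|<4r$. With $U=\sum_{i<l}u_{il}(\xi_i-\xi_l)$, set
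$$
\mathcal L^{(0)}=\pi\cdot\partial_\xi-\nabla U\cdot\partial_\pi,\qquad
\mathcal L^{(h)}=-\big(-\tfrac14\big)^h\sum_{|\alpha|=2h+1}\frac{\partial^\alpha U}{\alpha!}\,\partial_\pi^\alpha\quad(h\ge1).
$$
Define distributions $\mathfrak m_t^{(j)}$, supported at $z=0$ and of order at most $2j$, by
$$
\frac d{dt}\mathfrak m_t^{(j)}(b)=\sum_{0\le2h\le j}\mathfrak m_t^{(j-2h)}(\mathcal L^{(h)}b),\qquad
\mathfrak m_0^{(j)}(b)=\frac1{j!}\Big(\frac12\sum_iS_i:\nabla_{z_i}^2\Big)^jb\,(0). \tag{2}
$$
The vector field $\mathcal L^{(0)}$ vanishes at $0$, so the right side has order at most $2j$. Thus (2) is a finite linear system, and it involves only the Taylor coefficients of $U$ at $0$. We have $\mathfrak m^{(0)}_t=\delta_0$ and $\mathfrak m^{(j)}_t(1)=0$ for $j\ge1$. Put
$$
\mathfrak m_t=\sum_{j<M}\varepsilon^j\mathfrak m_t^{(j)},\qquad W_t^{(j)}(a)=\sum_{i}\mathfrak m_t^{(j)}\big(a(Z_i(t)+z_i)\big).
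$$

### Cell density matrices

Fix a smooth $0\le\theta\le1$ with $\theta=0$ on $|x|\le r_0+2r$ and $\theta=1$ on $|x|\ge r_0+3r$. For $I\subset\mathcal R$, let $J$ run over the injections $I\to\{1,\dots,N\}$. Write $x_J=(x_{J(i)})_{i\in I}$, and let $x_{J^c}$ denote the remaining variables. Put $D_I=\prod_{i\in I}D_i$ and
$$
\Theta_J=\prod_{m\notin J}\prod_{i\in I}\theta(x_m-q_i),\qquad
\gamma_I=\sum_J\int\Theta_J\,\big|1_{D_I}\psi_t(\cdot,x_{J^c})\big\rangle\big\langle1_{D_I}\psi_t(\cdot,x_{J^c})\big|\,dx_{J^c}.
$$
This is the joint state of the particles found in the cells $I$, with no other particle nearby. We regard it as an operator on $L^2(\mathbb R^{n|I|})$. For $b\in C_b^\infty(\mathbb R^{2n|I|})$ put
$$
\operatorname{Op}_tb=\operatorname{Op}\big(b(\cdot-Z_I(t))\big),\qquad \langle b\rangle_I=\operatorname{tr}(\gamma_I\operatorname{Op}_tb).
$$
For nonnegative numbers $\delta_i$ we write $\delta_I=\sum_{i\in I}\delta_i$.

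**Theorem 2.** *There is $\lambda$, depending only on the data, with the following property. For all $M,k\ge1$ there are $C,K,\eta_0$, depending only on $M$, $k$ and the data, such that the following hold for $\eta\le\eta_0$ and $t\in[0,T]$, with*
$$\mathfrak E_t=Ce^{\lambda Mt}(N\eta^M+\mathcal X).$$

*(a) $\big\|W_t^\varepsilon-\sum_{j<M}\varepsilon^jW_t^{(j)}\big\|_{-K}\le\mathfrak E_t$, and $\varepsilon^j\|W^{(j)}_t\|_{-K}\le CN(\eta e^{\lambda t})^j$ for $j<M$.*

*(b) There are $\delta_i(t)\ge0$ with $\sum_i\delta_i\le\mathfrak E_t$ such that $|\langle b\rangle_I-\mathfrak m_t(b)|\le\|b\|_{C^K}\,\delta_I$ whenever $1\le|I|\le k$.*

If all atoms are regular and $\eta=\varepsilon$, the error per atom is $C(\varepsilon e^{\lambda t})^M$. Since $\lambda$ does not depend on $M$ or $N$, the full expansion holds for $t\le c\log(1/\varepsilon)$ whenever $c<1/\lambda$.

All atoms are regular, on a time interval independent of $N$, for any data with bounded velocities and separations at least $2(r_0+5r)$. For spatially periodic Lennard-Jones data they are regular for all time, by conservation of the energy per period. In that case the constants do not depend on the number of periods.

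Ohsawa's equations [5] are
$$
\dot{\tilde q}=\tilde p,\quad \dot{\tilde p}=-\nabla V(\tilde q)-\tfrac\varepsilon4\nabla_{\tilde q}\operatorname{tr}\big(QQ^*\nabla^2V(\tilde q)\big),\quad \dot Q=P,\quad\dot P=-\nabla^2V(\tilde q)Q. \tag{3}
$$
Start them from $(q(0),p(0),\bigoplus Q_i,\bigoplus P_i)$. Let $W_t^{\rm G}(a)$ be the expectation of $\sum_m\operatorname{Op}(a)_m$ in the resulting Gaussian on $\mathbb R^{nN}$.

**Corollary 3.** *Let all atoms be regular and $M=2$. After enlarging $\lambda$ and decreasing $\eta_0$, the solution of (3) exists as long as $t\le T$ and $\eta e^{\lambda t}\le\eta_0$, and then*
$$N^{-1}\|W_t^\varepsilon-W_t^{\rm G}\|_{-K}\le C(\eta e^{\lambda t})^2 .$$

## 3. Static estimates

**Conventions.** Constants $A$ depend only on the data. Constants $C$, and those implied by $O(\cdot)$, may also depend on $M$, $k$ and finitely many derivatives of the symbols involved. None depends on $N$ or $t$. We take $\eta_0$ small enough that $C\varepsilon\le1$ where needed. Put $\kappa_{il}=\kappa(q_{il})$, so $\kappa_{ii}=1$. Separation and $s>n$ give
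$$
\sup_x\sum_{i}\kappa(x-q_i)\le A,\qquad |\partial^\alpha u_{il}|\le A_\alpha\kappa_{il}. \tag{4}
$$

We use semiclassical calculus only for a bounded number of atoms. For symbols in $C_b^\infty$ we need the following standard facts [17, Ch. 4], [18, Ch. 2].

* $\|\operatorname{Op}b\|\le C\|b\|_{C^K}$. Products have the Moyal expansion, with remainders bounded in operator norm. In particular, a product is $O(\varepsilon^\infty)$ if the symbols have disjoint supports.
* On $|x-y|\ge r$, the kernel of $\operatorname{Op}b$ is $O(\varepsilon^\infty|x-y|^{-\infty})$.
* The anti-Wick operator $\operatorname{Op}(e^{\varepsilon\Delta/4}c)$ has norm at most $\sup|c|$. Its expectation in a state $\gamma\ge0$ is the integral of $c$ against the positive Husimi measure of $\gamma$. In particular, $\|\operatorname{Op}b\|\le\sup|b|+C\varepsilon$.

The operator norm bounds pass to the torus, uniformly in $L$, by Floquet decomposition.

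Define functions on $X^N$ by
$$
w_i=\sum_m1_{D_i}(x_m)\prod_{m'\ne m}\theta(x_{m'}-q_i),\qquad \omega_m=1-\sum_lw_l\,1_{D_l}(x_m).
$$
Both take values in $[0,1]$, and they have the following properties.

* If $w_i>0$, exactly one particle lies in $D_i$, and all others are farther than $r_0+2r$ from $q_i$. Hence $\sum_m\omega_m=N-\sum_iw_i$.
* By (1), $\theta(\cdot-q_i)$ equals $0$ on $D_i$ and $1$ on every other cell. So $w_i$ and $\omega_m$ do not change when a particle moves within a cell.
* On $\{x_J\in D_I\}$ we have $\Theta_J=\prod_{i\in I}w_i$.

For fixed $I$, the sets
$$
\Omega_J=\Big\{x_J\in D_I,\ x_m\notin\bigcup_{i\in I}D_i\text{ for all }m\notin J\Big\}
$$
are disjoint. It follows that $\operatorname{tr}\gamma_I=\int\prod_{i\in I}w_i\,|\psi_t|^2\le1$.

Fix a smooth $\rho$ on $\mathbb R^{2n}$ with $\rho=|z|^2$ near $0$, $0<\rho\le1$ away from $0$, and $\rho=1$ for $|z|\ge r/4$. Let $\mu_I$ be the Husimi measure of $\gamma_I$ in the variables $z$. The *defect* of cell $i$ is
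$$
g_i=\int(1-w_i)|\psi_t|^2+\int\rho^M\,d\mu_i .
$$

For $l\notin I$, the operator $\gamma_I-\operatorname{tr}_l\gamma_{I\cup l}$ is given by the formula for $\gamma_I$ with the extra weight $1-w_l$. It is therefore nonnegative, with trace at most $g_l$. Hence
$$
|\langle b\rangle_{I\cup l}-\langle b\rangle_I|\le\|\operatorname{Op}b\|\,g_l,\qquad \int\sum_{i\in I}\rho(z_i)^M\,d\mu_I\le g_I,\qquad 1-\operatorname{tr}\gamma_I\le g_I. \tag{5}
$$

Call a symbol $b=\sum_{j<M}\varepsilon^jb_j$ *flat* if each $b_j\in C_b^\infty$ is $O(|z|^{2M-2j})$ at $0$.

**Lemma 4.** *If $b$ is flat, then $|\langle b\rangle_I-\int b_0\,d\mu_I|\le\frac12g_I+C\varepsilon^M$. Consequently, if $|b_0|\le\alpha\sum_{i\in I}\rho(z_i)^M$, then*
$$|\langle b\rangle_I|\le(\alpha+1)g_I+C\varepsilon^M.$$
*This hypothesis always holds with $\alpha=C$.*

*Proof.* Expanding $e^{-\varepsilon\Delta/4}$ to finite order gives
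$$
b=e^{\varepsilon\Delta/4}\Big(b_0+\sum_{1\le j<M}\varepsilon^jc_j\Big)+O(\varepsilon^M)\ \text{ in }C_b^\infty,\qquad c_j=\sum_{j'\le j}\frac{(-\Delta/4)^{j-j'}b_{j'}}{(j-j')!}.
$$
Each $c_j$ is bounded and is $O(|z|^{2M-2j})$. Young's inequality gives
$$\sum_j\varepsilon^j|c_j|\le\tfrac12\sum_{i\in I}\rho(z_i)^M+C\varepsilon^M.$$
Integrate against $\mu_I$ and use (5). ∎

## 4. Evolution of cell observables

Let $1_{\rm out}$ be the indicator of $X\setminus\bigcup_iD_i$. Define
$$
G=\sum_ig_i,\qquad E_{\rm out}=\sum_m\int1_{\rm out}(x_m)|\hat p_m\psi_t|^2,\qquad \mathcal D=G+E_{\rm out}+N_{\rm ex},
$$
$$
\sigma_i=\sum_m\int\kappa(x_m-q_i)\Big(\omega_m|\psi_t|^2+1_{\rm out}(x_m)|\hat p_m\psi_t|^2\Big)+\sum_l\kappa_{il}g_l+\sum_{j\notin\mathcal R}\kappa(q_i-q_j).
$$
By (4) and the identity $\sum_m\omega_m=N_{\rm ex}+\sum_i(1-w_i)$,
$$
\sum_i\sigma_i\le A\mathcal D. \tag{6}
$$
Write $\dot p_i=-\sum_{l\ne i}\nabla v(q_{il})+f_i$. The force $f_i$ exerted by the exceptional atoms satisfies $|f_i|\le A\min(1,\sigma_i)$.

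Set $\mathcal L=\sum_{2h<M}\varepsilon^{2h}\mathcal L^{(h)}=\pi\cdot\partial_\xi+\sum_{i<l}\mathcal L_{il}$, where $\mathcal L_{il}=\mathcal L_{li}$ collects the terms containing $u_{il}$. For $b$ depending on $z_I$, abbreviate
$$
\langle\mathcal Lb\rangle=\langle\pi\cdot\partial_\xi b\rangle_I+\sum_{\{i,l\}\cap I\ne\emptyset}\langle\mathcal L_{il}b\rangle_{I\cup\{i,l\}} .
$$

Fix a smooth $0\le\zeta\le1$ supported in $|\xi|<r$, with $\zeta=1$ on $|\xi|\le3r/4$. Put $\zeta_I=\prod_{i\in I}\zeta(\xi_i)$. For $b$ supported in $\{|z_i|\le r/2\text{ for all }i\in I\}$, define
$$
B=\zeta_I(\operatorname{Op}_tb)\zeta_I,\qquad [b]_I=\operatorname{tr}(\gamma_IB).
$$
Then $[b]_I=\langle b\rangle_I+O(\varepsilon^M)$.

**Lemma 5.** *Let $b$ be real, supported as above, and $C^1$ in $t$ with values in $C_b^\infty$. Then*
$$
\Big|\frac d{dt}[b]_I-\langle\partial_tb\rangle_I-\langle\mathcal Lb\rangle\Big|\le\big(A_{|I|}\|b\|_{C^1}+C\varepsilon\big)\sigma_I+C\varepsilon^M .
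$$
*Here $C$ depends on $b$ and $\partial_tb$ only through their $C_b^\infty$ bounds at time $t$.*

*Proof.* We have $[b]_I=\langle\psi_t,\mathsf O\psi_t\rangle$ with $\mathsf O=\sum_J\Theta_JB_J$, where $B_J$ acts in the variables $x_J$.

We first justify differentiation. Where $\Theta_J\ne0$ and $x_J\in D_I$, the potential $V$ equals the mutual interaction of the particles outside $J$ plus a function that is bounded for fixed $N$. The mutual interaction commutes with $\Theta_JB_J$. Hence $\mathsf O$ is bounded on $\mathcal Q$. It is also self-adjoint and norm-differentiable in $t$ on $L^2$. Since $\psi\in C(\mathbb R;\mathcal Q)\cap C^1(\mathbb R;\mathcal Q^*)$,
$$
\frac d{dt}[b]_I=\langle\psi,\dot{\mathsf O}\psi\rangle+\frac i\varepsilon\big(\mathfrak h(\psi,\mathsf O\psi)-\mathfrak h(\mathsf O\psi,\psi)\big).
$$
In the $J$-th term, the mutual interaction of the particles outside $J$ cancels, however singular it is. Four kinds of terms remain. We call a term *admissible* if it is bounded by the right side of the lemma.

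*(i) Derivatives of $\Theta_J$.* The time derivative and the kinetic energies of the particles $m\notin J$ give
$$
\sum_J\langle\psi,\dot\Theta_JB_J\psi\rangle+\sum_J\sum_{m\notin J}\operatorname{Re}\langle\hat p_m\psi,(\nabla_m\Theta_J)B_J\psi\rangle .
$$
Both factors in each inner product may be restricted to $\Omega_J$. Moreover $|\nabla\theta(x_m-q_i)|\le A\kappa(x_m-q_i)1_{\rm out}(x_m)$, and $1_{\rm out}(x_m)\le\omega_m$. By Cauchy–Schwarz and the disjointness of the $\Omega_J$, the sum is at most $A_{|I|}\|B\|\sigma_I$ in absolute value. It is admissible.

*(ii) Motion in the cells.* Terms in which $\zeta_I$ is differentiated are $O(\varepsilon^\infty)$. Therefore
$$
\dot B+\frac i\varepsilon\Big[\tfrac12\sum_{i\in I}\hat p_i^2,B\Big]=\operatorname{Op}_t\Big(\partial_tb+\pi\cdot\partial_\xi b+\sum_{i\in I}\Big(\sum_{l\ne i}\nabla v(q_{il})-f_i\Big)\cdot\partial_{\pi_i}b\Big)+O(\varepsilon^M). \tag{7}
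$$
The terms containing $f_i$ are admissible.

*(iii) Interactions within $J$.* On $D_i\times D_l$, the pair potential equals
$$v(q_{il})+\nabla v(q_{il})\cdot(\xi_i-\xi_l)+u_{il}(\xi_i-\xi_l).$$
By the Moyal expansion, $i/\varepsilon$ times its commutator with $B$ is
$$
\operatorname{Op}_t\big(\mathcal L_{il}b-\nabla v(q_{il})\cdot(\partial_{\pi_i}-\partial_{\pi_l})b\big)+O(\kappa_{il}\varepsilon^M). \tag{8}
$$
For $i,l\in I$, the second term cancels the corresponding terms of (7).

*(iv) Interaction of particle $J(i)$ with a particle $m\notin J$.* Insert $1=\omega_m+\sum_lw_l1_{D_l}(x_m)$. For $x_J\in D_I$ these weights do not depend on $x_J$, and only $l\notin I$ contributes.

On the support of $\Theta_J$ we have $|x_m-q_i|\ge r_0+2r$. Thus $v(\cdot-x_m)$ is smooth on the ball of radius $2r$ around $q_i$, with derivatives bounded by $A_\alpha\kappa(x_m-q_i)$. Its commutator with $B_J$, divided by $\varepsilon$, has norm at most $(A\|b\|_{C^1}+C\varepsilon)\kappa(x_m-q_i)$. By disjointness of the $\Omega_J$, the terms with $\omega_m$ are admissible.

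The terms with $w_l1_{D_l}(x_m)$, summed over $J$ and $m$, give exactly the trace of the commutator (8) against $\gamma_{I\cup l}$. Its first part is $\langle\mathcal L_{il}b\rangle_{I\cup l}$. By (5), its second part cancels the corresponding term of (7) up to $(A\|b\|_{C^1}+C\varepsilon)\kappa_{il}g_l$. Summing over $l$ with (4) completes the proof. ∎

## 5. The main estimate

**Proposition 6.** $\ \mathcal D(t)\le Ce^{AMt}(N\eta^M+\mathcal X)$.

Fix a smooth $0\le\chi\le1$ supported in $|z|<r/2$, with $\chi=1$ on $|z|\le r/4$. Define the energy in the cells by
$$
e_i=\tfrac12\chi(z_i)|p_i+\pi_i|^2,\qquad e_{il}=\chi(z_i)\chi(z_l)\,v(q_{il}+\xi_i-\xi_l),\qquad \mathcal E=\sum_i[e_i]_i+\sum_{i<l}[e_{il}]_{\{i,l\}} .
$$
Call a symbol *remote* if it vanishes wherever all its variables satisfy $|z_i|\le r/4$. A remote symbol is flat, and $\sum_{i\in I}\rho(z_i)^M\ge1$ on its support. By Lemma 4,
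$$
|\langle b\rangle_I|\le(1+\sup|b_0|)\,g_I+C\varepsilon^M\qquad\text{for remote }b. \tag{9}
$$
When a symbol carries a factor such as $\kappa_{il}$, we divide by that factor before applying (9) or Lemmas 4 and 5.

### Step 1. Growth of the defects

Put $\tilde G=\sum_i(1-[1-\rho^M]_i)$. Lemma 4 gives
$$|\tilde G-G|\le\tfrac12G+CN\varepsilon^M.$$

The symbols $\pi\cdot\partial_\xi\rho^M$ and $\mathcal L_{il}\,\rho(z_i)^M$ are flat. Indeed, their leading terms vanish to order $2M$, and for $h\ge1$ the coefficient of $\varepsilon^{2h}$ vanishes to order $2M-2h-1\ge2M-4h$.

Write $\rho_i=\rho(z_i)$. We have $|\pi\cdot\partial_\xi\rho^M|\le AM\rho^M$ and
$$
|\nabla u_{il}(\xi_i-\xi_l)|\,|\nabla\rho_i^M|\le AM\kappa_{il}\big(\rho_i^{1/2}+\rho_l^{1/2}\big)\rho_i^{M-1/2}\le AM\kappa_{il}\big(\rho_i^M+\rho_l^M\big).
$$
Also $\|1-\rho^M\|_{C^1}\le AM$. Lemmas 4 and 5, together with (4) and (6), give
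$$
|d\tilde G/dt|\le AM\mathcal D+CN\varepsilon^M. \tag{10}
$$

### Step 2. The energy in the cells is almost conserved

Apply Lemma 5 to each term of $\mathcal E$. By (4) and (6), the errors sum to at most $A\mathcal D+CN\varepsilon^M$. To treat the main terms, put
$$
c_{il}=\chi(z_i)\chi(z_l)\,(p_i+\pi_i)\cdot\nabla v(q_{il}+\xi_i-\xi_l).
$$

The expression $(\partial_t+\mathcal L)e_i$ is the sum of three contributions:

* the remote symbol $\pi_i\cdot\partial_{\xi_i}e_i$;
* the symbol $\chi(z_i)(p_i+\pi_i)\cdot f_i$, whose expectation is at most $A\sigma_i$ in absolute value;
* for each $l\neq i$, the symbol $-\chi(z_i)(p_i+\pi_i)\cdot\nabla v(q_{il})+\mathcal L_{il}e_i$, which equals $-c_{il}$ plus a remote symbol of size $\kappa_{il}$.

By (5), we may evaluate the last symbol entirely in $\gamma_{\{i,l\}}$, at a cost $A\kappa_{il}g_l$.

Since $\nabla v$ is odd, $(\partial_t+\pi\cdot\partial_\xi)e_{il}$ equals $c_{il}+c_{li}$ plus a remote symbol of size $\kappa_{il}$. For $i'\in\{i,l\}$, the symbol $\mathcal L_{i'l'}e_{il}$ is remote of size $\kappa_{il}\kappa_{i'l'}$, because a momentum derivative must fall on $\chi$.

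The terms $c_{il}$ cancel in the sum. The remaining terms are bounded using (9) and (4). Thus
$$
|d\mathcal E/dt|\le A\mathcal D+CN\varepsilon^M. \tag{11}
$$

### Step 3. Stability controls the stray kinetic energy

We show that
$$
\mathfrak h(\psi_t,\psi_t)\ge\mathcal E+\tfrac12E_{\rm out}-A(G+N_{\rm ex})-CN\varepsilon^M. \tag{12}
$$

*Kinetic energy.* Let $Y=\zeta\operatorname{Op}_t\big(\chi(z_i)(p_i+\pi_i)\big)\zeta$. For $f\in H^1(D_i)$, extended by zero, we have
$$
\|\hat pf\|^2_{L^2(D_i)}\ge2\operatorname{Re}\langle\hat pf,Yf\rangle_{L^2(D_i)}-\|Yf\|^2=\big\langle f,(\hat p\cdot Y+Y\cdot\hat p-Y^2)f\big\rangle .
$$
There is no boundary term, since $Yf$ has compact support in $D_i$. Up to $O(\varepsilon^M)$, the last operator has symbol $2e_i$ plus a remote symbol.

Apply this inequality in the variable $x_m$. Multiply by $\prod_{m'\ne m}\theta(x_{m'}-q_i)\le1$, integrate over the other variables, and sum over $m$. By (9),
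$$
\tfrac12\sum_m\int1_{D_i}(x_m)|\hat p_m\psi_t|^2\ge[e_i]_i-Ag_i-C\varepsilon^M .
$$
The region outside the cells contributes exactly $\frac12E_{\rm out}$.

*Potential energy.* Fix a configuration and let $\mathcal S=\{i:w_i>0\}$. For $i\in\mathcal S$, let $x_{(i)}$ be the particle in $D_i$. By stability, the other $N-|\mathcal S|$ particles have mutual energy at least $-B_0(N-|\mathcal S|)$. Each of them is farther than $r_0+r$ from every $x_{(i)}$. By (4), its total interaction with these particles is therefore at least $-A$.

Inserting weights $w_iw_l$ in the interactions between the $x_{(i)}$ costs at most $A\sum_{i\in\mathcal S}(1-w_i)$. Hence, pointwise,
$$
V\ge\sum_{i<l}w_iw_l\,v(x_{(i)}-x_{(l)})-A\Big(N-\sum_iw_i\Big).
$$
The expectation of the $(i,l)$ term is the trace of the pair potential against $\gamma_{\{i,l\}}$. After the cutoff used for $u_{il}$, this potential differs from $e_{il}$ by a remote symbol of size $\kappa_{il}$. Now (9) and (4) give (12).

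### Step 4. Initial values and conclusion

The $\varphi_j$ have disjoint supports. So the energy and the $\gamma_I(0)$ are the same for the product state and for its symmetrization or antisymmetrization, and
$$\gamma_I(0)=\bigotimes_{i\in I}|\varphi_i\rangle\langle\varphi_i|.$$
This is within $C\eta^M$ in trace norm of a Gaussian state whose Wigner and Husimi covariances are $O(\eta)$. Therefore $g_i(0)\le C\eta^M$ and $\frac12\|\hat p\varphi_i\|^2=[e_i]_i+O(\eta^M)$.

By (9), the pair energies of regular atoms are $[e_{il}]_{\{i,l\}}+O(\kappa_{il}\eta^M)$. By (4), the interaction between regular and exceptional atoms is at most $AN_{\rm ex}$. Thus
$$
G(0)\le CN\eta^M,\qquad \mathfrak h(\psi_0,\psi_0)-\mathcal E(0)\le C(N\eta^M+\mathcal X).
$$

The total energy is conserved, so (11) and (12) bound $E_{\rm out}(t)$, while (10) bounds $G(t)$. Together they give
$$
\mathcal D(t)\le C(1+t)(N\eta^M+\mathcal X)+AM\int_0^t\mathcal D .
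$$
Gronwall's inequality proves Proposition 6. ∎

## 6. Proofs of Theorem 2 and Corollary 3

### Bounds for the moment hierarchy

Let $\mathsf T$ denote the Taylor polynomial at $0$ of degree less than $2M$. Let $b$ be a monomial of degree $d\in[1,2M-1]$, whose factors belong to the atoms $i_1,\dots,i_d$, with repetition. Then $\mathsf T\mathcal Lb$ has two parts.

* The linear part of $\mathcal L^{(0)}$ replaces the $\nu$-th factor by a linear form. The coefficients of this form on atom $l$ are at most $A\kappa_{i_\nu l}$.
* The rest consists, for each $\nu$ and $l$, of at most $C$ monomials in the atoms $i_1,\dots,i_d,l$. Each either has degree greater than $d$ and coefficient $O(\kappa_{i_\nu l})$, or has coefficient $O(\varepsilon^2\kappa_{i_\nu l})$.

Let $\Xi$ be a linear functional on polynomials of degree less than $2M$, with $\Xi(1)=0$. For $\tau\in(0,1)$, define the norms
$$
\|\Xi\|_\infty=\max_b\tau^{-d}|\Xi(b)|,\qquad
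\|\Xi\|_1=\min\Big\{\sum_i\delta_i:\ \delta_i\ge0,\ |\Xi(b)|\le\tau^d\sum_{\nu=1}^d\delta_{i_\nu}\text{ for all }b\Big\}.
$$
If $(\delta_i)$ satisfies the constraints for $\Xi$, the description above and (4) give
$$
|\Xi(\mathsf T\mathcal Lb)|\le\tau^d\big(AM+C\tau+C\varepsilon^2\tau^{-2M}\big)\sum_\nu\sum_l\kappa_{i_\nu l}\delta_l .
$$
Choose first $\tau$ and then $\eta_0$ small, depending on $M$. By (4),
$$
\|\Xi\circ\mathsf T\mathcal L\|_1\le AM\|\Xi\|_1,\qquad \|\Xi\circ\mathsf T\mathcal L^{(0)}\|_\infty\le AM\|\Xi\|_\infty , \tag{13}
$$
where the second bound follows from the same description.

Apply the second bound, with $j+1$ in place of $M$, to equation (2) for $j\ge1$. The terms with $h\ge1$ involve only lower coefficients. Induction on $j$ and Gronwall's inequality give, for every monomial $b$,
$$
|\varepsilon^j\mathfrak m_t^{(j)}(b)|\le C_j(\eta e^{At})^j. \tag{14}
$$
This proves the second assertion of Theorem 2(a).

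### Proof of Theorem 2(b)

Let $b$ be a monomial as above, and let $I$ be its set of atoms. Define
$$\mathfrak n_t(b)=\Big[b\prod_{i\in I}\chi(z_i)\Big]_I,\qquad \mathfrak n_t(1)=1.$$
Any $c\in C_b^\infty$ differs by a flat symbol from the sum of its Taylor monomials, cut off in this way. Lemma 4 and (5) therefore give
$$
|\langle c\rangle_I-\mathfrak n_t(\mathsf Tc)|\le C\|c\|_{C^K}(g_I+\varepsilon^M). \tag{15}
$$
Combining (15) with Lemma 5, we get
$$
\tfrac d{dt}\mathfrak n_t(b)=\mathfrak n_t(\mathsf T\mathcal Lb)+O(\sigma_I+\varepsilon^M).
$$
By (2), $\mathfrak m_t$ satisfies the same linear equation up to the terms $\varepsilon^{j+2h}\mathfrak m_t^{(j)}(\mathcal L^{(h)}b)$ with $j<M$, $2h<M$ and $j+2h\ge M$. By (14), these terms are $O(\eta^Me^{AMt})$.

Put $\Xi_t=\mathfrak n_t-\mathfrak m_t$. The values $\mathfrak m_0(b)$ are exactly the moments of the initial Gaussian, so $\|\Xi_0\|_1\le CN\eta^M$. By (13) and (6),
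$$
\|\Xi_t\|_1\le CN\eta^M+\int_0^t\Big(AM\|\Xi_{t'}\|_1+C\mathcal D(t')+CN\eta^Me^{AMt'}\Big)dt' .
$$
Proposition 6 and Gronwall's inequality give $\|\Xi_t\|_1\le Ce^{\lambda Mt}(N\eta^M+\mathcal X)$, with $\lambda$ depending only on the data. Let $(\delta_i')$ attain the minimum defining $\|\Xi_t\|_1$. By (15), assertion (b) holds with $\delta_i=C(\delta_i'+g_i+\varepsilon^M)$. ∎

### Proof of Theorem 2(a)

Let $\|a\|_{C^K}\le1$. Let $\Gamma$ be the sum of the $N$ one-particle density matrices, so that $W^\varepsilon_t(a)=\operatorname{tr}(\Gamma\operatorname{Op}a)$. The operators $1_{D_i}\Gamma1_{D_i}-\gamma_i$ are nonnegative. Their traces sum to at most
$$N-\sum_i\operatorname{tr}\gamma_i\le N_{\rm ex}+G. \tag{16}$$

Put $F_c(x)=\sum_i\zeta(c(x-q_i))$ for $c=1,2,4$. These functions are bounded in $C_b^\infty$, uniformly in $N$. By disjointness of supports, in operator norm,
$$
\operatorname{Op}a=F_1\operatorname{Op}(aF_2)F_1+(1-F_4)\operatorname{Op}\big(a(1-F_2)\big)(1-F_4)+O(\varepsilon^M).
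$$
By (9), the second term contributes at most
$$C\operatorname{tr}\big(\Gamma(1-F_4)\big)\le C\Big(N-\sum_i\langle\zeta(4\xi_i)\rangle_i\Big)\le C(\mathcal D+N\varepsilon^M).$$

In the first term, consider the part of the kernel that joins different cells, or different periodic copies of a cell. It has operator norm $O(\varepsilon^M)$, by the off-diagonal kernel bound and Schur's test. In the diagonal blocks we may replace $\Gamma$ by $\gamma_i$, at a total cost $C\mathcal D$, by (16). Up to $O(\varepsilon^M)$, the $i$-th block has a symbol that agrees with $a$ near $Z_i$. Lemma 4 now gives
$$
\Big|W_t^\varepsilon(a)-\sum_i\langle a(Z_i+z_i)\rangle_i\Big|\le C(\mathcal D+N\varepsilon^M).
$$
Proposition 6 and part (b) finish the proof. ∎

### Proof of Corollary 3

Write $\mathfrak m_t^{(1)}(b)=y\cdot\nabla b(0)+\frac12S:\nabla^2b(0)$, and let $\mathsf F(q)=\begin{pmatrix}0&1\\-\nabla^2V(q)&0\end{pmatrix}$. Equation (2) becomes
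$$
\dot S=\mathsf F(q)S+S\,\mathsf F(q)^T,\qquad \dot y=\mathsf F(q)y-\big(0,\tfrac12\nabla^3V(q):S_{\xi\xi}\big),\qquad y(0)=0 .
$$
Let $\Sigma$ be the Wigner covariance of the Gaussian solving (3), and put $\tilde y=(\tilde q-q,\tilde p-p)$. In this proof, $|\cdot|$ denotes the largest absolute value of an entry.

As long as $|\tilde y|\le r/\sqrt n$, (4) bounds by $A$ the absolute row sums of $\nabla^2V$, $\nabla^3V$ and $\nabla^4V$ between $q$ and $\tilde q$. Here a row sum fixes one index and sums over all the others. Equations (3) give
$$
\dot\Sigma=\mathsf F(\tilde q)\Sigma+\Sigma\,\mathsf F(\tilde q)^T,\qquad
\dot{\tilde y}=\mathsf F(q)\tilde y-\big(0,\tfrac12\nabla^3V(q):\Sigma_{\xi\xi}\big)+O(|\tilde y|^2+|\tilde y||\Sigma|).
$$
Gronwall's inequality gives $|\Sigma|+|\tilde y|\le A\eta e^{At}$. Hence the condition on $\tilde y$ persists while $\eta e^{\lambda t}\le\eta_0$. Subtracting the two systems and applying Gronwall's inequality again gives
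$$|\Sigma-\varepsilon S|+|\tilde y-\varepsilon y|\le A\eta^2e^{At}.$$

Now expand $a$ to third order around the centre of each one-atom marginal. The centred odd Gaussian moments vanish, so
$$\|W^{\rm G}_t-W_t^{(0)}-\varepsilon W_t^{(1)}\|_{-K}\le CN\eta^2e^{At}.$$
Theorem 2(a) with $M=2$ completes the proof. ∎

## 7. Proof of Theorem 1

Thermal data contain arbitrarily fast atoms as $N\to\infty$. We declare the atoms above an energy threshold $R$ exceptional. Their fraction decays like $e^{-cR}$, while the Gronwall factor grows only like $\exp(CR^{7/12})$.

In this section $i$ ranges over all atoms, and constants may depend on $\varrho,\beta,T,M$.

The Lennard-Jones potential is stable on $\mathbb R^3$ [19, §3.2]. Apply this to large periodic repetitions of a configuration. Since the interaction of an atom with its own images is negative, the periodized $v$ is stable with the same constant.

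Put
$$
s_i^{(k)}=\sum_{j\ne i}\sum_{\nu\in\mathbb Z^3}|q_i-q_j+L\nu|^{-k},\qquad E_i=|p_i|^2+s_i^{(12)}+s_i^{(6)} .
$$
The classical flow is global and preserves the Gibbs measure.

**Lemma 7.** *There are $c,C>0$, independent of $N$, with $\mathbb E\sup_{0\le t\le T}e^{2cE_i(t)}\le C$.*

*Proof.* The interaction energy of atom $i$ is $V_i=s_i^{(12)}-s_i^{(6)}$. Conditionally on the other positions,
$$\mathbb E\big(e^{\beta V_i}\mid (q_j)_{j\ne i}\big)=L^3\Big/\int e^{-\beta V_i}dq_i.$$
Remove from the torus a ball of volume at most $1/(2\varrho)$, with radius depending only on $\varrho$, around each other atom. At least half the volume remains, and the average of $V_i$ over it is at most $C$. Jensen's inequality gives $\mathbb Ee^{\beta V_i}\le C$.

Next we control the attractive part. Divide the torus into congruent cubes $\mathsf c$ with side in $[\frac12,1]$. Put $\alpha_{\mathsf c}=1+\max_{q_j\in\mathsf c}s_j^{(12)}$, with $\alpha_{\mathsf c}=1$ for an empty cube. Every atom in $\mathsf c$ is at distance at least $\alpha_{\mathsf c}^{-1/12}$ from all other atoms. So $\mathsf c$ contains at most $C\alpha_{\mathsf c}^{1/4}$ atoms, and for $q_i\in\mathsf c$
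$$
s_i^{(6)}\le C\sum_{\mathsf c'}\big(1+\operatorname{dist}(\mathsf c,\mathsf c')\big)^{-6}\alpha_{\mathsf c'}^{3/4}.
$$
The logarithm of the number of atoms in a nonempty $\mathsf c$ obeys the same bound. The weights are summable and translation invariant, so Jensen's inequality gives
$$
\sum_ie^{\beta s_i^{(6)}}\le\sum_{\mathsf c}\exp\big(C\alpha_{\mathsf c}^{3/4}\big)\le CN+\sum_ie^{\beta s_i^{(12)}/2}.
$$
Combine this with $2e^{\beta s_i^{(12)}/2}\le e^{\beta V_i}+e^{\beta s_i^{(6)}}$ to get
$$\sum_ie^{\beta s_i^{(12)}/2}\le CN+\sum_ie^{\beta V_i}.$$
By exchangeability, $s_i^{(12)}$ and $s_i^{(6)}$ have exponential moments bounded uniformly in $N$. The momenta are Gaussian, so $\mathbb Ee^{4cE_i}\le C$ for some $c>0$.

Finally we use stationarity, as in Lanford's treatment of infinite systems [20]. Differentiating $E_i$ and integrating out the momenta gives
$$\mathbb E\dot E_i^2\le C\,\mathbb E\big(s_i^{(13)}+s_i^{(7)}\big)^2\le C\,\mathbb EE_i^{13/6}\le C.$$
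Therefore, by Cauchy–Schwarz,
$$
\mathbb E\sup_{t\le T}e^{2cE_i(t)}\le\mathbb Ee^{2cE_i}+2cT\,\mathbb E\big(|\dot E_i|e^{2cE_i}\big)\le C.\qquad∎
$$

### Truncation and scaling

For $R\ge1$ let $\mathcal R_R=\{i:\sup_{t\le T}E_i(t)\le R\}$. Let $W^{(j),R}$ be the coefficients defined with this set of regular atoms.

The choice of $r_j$ gives
$$\|\hat p\varphi_j\|^2\le C\big(|p_j|^2+r_j^2+\varepsilon^2r_j^{-2}\big)\le C(1+E_j(0)).$$
On the supports of the packets, all distances are at least half the classical distances. Hence $\mathcal X\le C\sum_{j\notin\mathcal R_R}(1+E_j(0))$, and Lemma 7 gives
$$
\mathbb E\mathcal X\le CNe^{-cR}. \tag{17}
$$

Now change units:
$$
x'=R^{1/12}x,\qquad p'=R^{-1/2}p,\qquad H'=H/R,\qquad t'=R^{7/12}t,\qquad\varepsilon'=R^{-5/12}\varepsilon .
$$
The new potential is the periodization of $|x'|^{-12}-R^{-1/2}|x'|^{-6}$. It satisfies the hypotheses of Section 2 with $s=6$, $r_0=\frac12$ and $r=\frac1{10}$, uniformly in $R$ and $L$. The atoms of $\mathcal R_R$ satisfy (1) with $\Lambda=12$.

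The Gaussians now have $Q_i=R^{7/24}$ and $P_i=iR^{-7/24}$, so we may take $\eta=R^{1/6}\varepsilon$. If $\varepsilon\le\varepsilon_1R^{-1/4}$ with $\varepsilon_1$ small, every packet has radius less than $r$ in the new units. A regular packet has $r_i=\varepsilon^{1/3}$, so it differs from its Gaussian by $O(\exp(-c'\varepsilon^{-1/3}))$ in the required norm. Thus Theorem 2 applies at order $M+1$.

The series $\sum_j\varepsilon^jW^{(j),R}$ is unchanged by the change of units, since the equations and initial data in (2) transform covariantly. The $C^K$ norms change by at most a power of $R$. Write
$$
\|W\|_*=N^{-1}\mathbb E\sup_{t\le T}\|W_t\|_{-K},\qquad \mathcal P_R(\varepsilon)=\sum_{j\le M}\varepsilon^jW^{(j),R},\qquad\Phi(R)=\exp(CR^{7/12}).
$$
Theorem 2(a) and (17) give, for $0<\varepsilon\le\varepsilon_1R^{-1/4}$ and $j\le M$,
$$
\|W^\varepsilon-\mathcal P_R(\varepsilon)\|_*\le\Phi(R)\big(\varepsilon^{M+1}+e^{-cR}\big),\qquad \|W^{(j),R}\|_*\le\Phi(R). \tag{18}
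$$

### Removing the truncation

The quantum state does not depend on $R$, and the coefficients do not depend on $\varepsilon$. This lets us compare different truncations.

Put $\varepsilon_R=e^{-cR/(M+1)}$. For $R\ge R_0$ with $R_0$ large, (18) applies to both $R$ and $2R$ on $(0,\varepsilon_R]$. On this interval,
$$
\|\mathcal P_R(\varepsilon)-\mathcal P_{2R}(\varepsilon)\|_*\le4\Phi(2R)\,\varepsilon_R^{M+1}.
$$
The difference $\mathcal P_R-\mathcal P_{2R}$ is a polynomial of degree at most $M$. Lagrange interpolation at the points $k\varepsilon_R/(M+1)$, $1\le k\le M+1$, gives
$$
\|W^{(j),R}-W^{(j),2R}\|_*\le C\Phi(2R)\,\varepsilon_R^{M+1-j},\qquad 0\le j\le M .
$$
Since $7/12<1$, for $R_0$ large these bounds decrease at least geometrically along $R,2R,4R,\dots$

For fixed $N$, almost surely every atom is regular once $R$ is large enough, and then $W^{(j),R}=W^{(j)}$. Summing the differences gives
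$$
\|W^{(j)}-W^{(j),R}\|_*\le C\Phi(2R)\,\varepsilon_R^{M+1-j}. \tag{19}
$$
Taking $R=R_0$ in (18) and (19) shows that $\|W^{(j)}\|_*\le C$ for $j\le M$.

Given $\varepsilon\le\varepsilon_0:=\varepsilon_{R_0}$, choose $R$ with $\varepsilon_R=\varepsilon$. Then (18) and (19) yield
$$
\Big\|W^\varepsilon-\sum_{j\le M}\varepsilon^jW^{(j)}\Big\|_*\le C\exp\Big(C\big(\log\tfrac1\varepsilon\big)^{7/12}\Big)\varepsilon^{M+1}\le C\varepsilon^M .
$$
The term $j=M$ also has norm at most $C\varepsilon^M$. This proves Theorem 1. ∎
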